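\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\J}{\mathsf J}
\newcommand{\D}{\mathcal D}
\newcommand{\Y}{\mathcal Y}
\newcommand{\one}{\mathbf 1}
\newcommand{\Zs}{Z^{\star}}
\newcommand{\ZD}{Z^{\mathrm D}}
\DeclareMathOperator{\Lim}{Lim}

\begin{document}
\title{Phase Diagram of the Open KPZ Equation at a Junction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The explicit stationary measure of the open KPZ equation encodes a phase transition: an endpoint raises the growth velocity exactly when its Neumann parameter is negative, and it does so quadratically. This article determines what becomes of that transition when $n\ge2$ half-lines meet at a vertex with boundary parameter $A$, where no exact solution is available. For $n=2$ the transition is at $A=0$, and the excess velocity at $A=-\varepsilon$ lies between $e^{-C/\varepsilon}$ and $e^{-c/\varepsilon}$. This is the essential singularity predicted in the 1990s for the KPZ equation with a point defect. For $n\ge3$ the transition disappears. The vertex accelerates growth however repulsive it is, by an amount of order $(\log A)^{-2}$. In particular, a junction of three or more long edges has no maximal current phase.
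\end{abstract}
\maketitle

\section{Introduction}

The KPZ equation \cite{KPZ} $\partial_tH=\frac12\partial_x^2H+\frac12(\partial_xH)^2+\xi$ models an interface driven by a space-time white noise $\xi$. Its solution is defined as $H=\log Z$, where
\begin{equation}\label{e:she}
\partial_tZ=\tfrac12\partial_x^2Z+\xi Z .
\end{equation}
On the line the interface moves with velocity $-1/24$. The open KPZ equation \cite{CS} lives on an interval or a half-line, and a Neumann parameter $u$ at an endpoint means that the inward derivative of $Z$ equals $(u-\frac12)Z$ there. The stationary measure on an interval is now known explicitly \cite{CK,BKWW,BLD,Him,SY}. It describes a phase transition induced by the boundary. When both endpoints have nonnegative parameters, a long system keeps the velocity $-1/24$; this is the maximal current phase. When the smaller parameter $u$ is negative, that endpoint drives the whole system and the velocity rises by $u^2/2$ \cite{Kar,Bar}.

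These results come from the matrix product ansatz and related integrable structures. No such structure is known when the boundary point joins several edges, and the phase diagram in that case is the subject of this article.

Let $S_n$ be the star formed by $n$ half-lines glued at the origin, and write $|x|$ for the distance to the vertex. We consider \eqref{e:she} on $S_n$, with independent noises on the edges, with $Z$ continuous at the vertex, and with
\begin{equation}\label{e:vertex}
\frac1n\sum_{i=1}^n\partial_xZ_i(t,0)=A\,Z(t,0),\qquad A\in\R.
\end{equation}
Here $Z_i$ is the restriction of $Z$ to the $i$-th edge. The vertex is repulsive for $A>0$. The case $n=1$ is the open KPZ equation with $u=A+\frac12$. The case $n=2$ is the KPZ equation on the line with the extra source $-A\delta_0$.

\begin{definition}\label{d:J}
Let $\Zs(s,x;t,y)$ be the fundamental solution of \eqref{e:she}--\eqref{e:vertex}, multiplied by $e^{(t-s)/24}$. For a unit interval $U$ inside an edge, set
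\[
\omega(T):=\E\iint_{U\times U}\log\Zs(0,x;T,y)\,dx\,dy,\qquad \J_n(A):=\lim_{T\to\infty}\frac{\omega(T)}T=\sup_{T}\frac{\omega(T)}T ,
\]
where $T$ runs over the positive integers. We call $\J_n(A)$ the \emph{excess velocity}.
\end{definition}

In Section \ref{ss:junction} we check that the limit exists, does not depend on $U$, and is nonincreasing in $A$. The main result is the following.

\begin{theorem}\label{t:main}
\begin{enumerate}
\item Let $n=2$. Then $\J_2(A)=0$ for $A\ge0$, and there are $c,C,\varepsilon_0>0$ such that
\[
e^{-C/\varepsilon}\le\J_2(-\varepsilon)\le e^{-c/\varepsilon}\qquad\text{for }0<\varepsilon\le\varepsilon_0 .
\]
\item Let $n\ge3$. Then $\J_n(A)>0$ for every $A\in\R$, and there are $c,C>0$, depending on $n$, such that
\[
\frac c{(\log A)^2}\le\J_n(A)\le\frac C{(\log A)^2}\qquad\text{for }A\ge2 .
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:finite}
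Cut each edge of $S_n$ at length $L$ and impose arbitrary Neumann parameters at the $n$ free ends. The excess velocity of this open system has lower limit at least $\J_n(A)$ as $L\to\infty$. Hence for $n\ge3$ no choice of parameters gives a maximal current phase.
\end{corollary}

The case $n=2$ is the continuum form of the slow bond problem of Wolf and Tang \cite{WT} and Janowsky and Lebowitz \cite{JL}. Renormalization group arguments \cite{TL,BK,HN,KL} predict that the effective strength $g$ of the defect at time scale $T$ obeys $dg/d\log T\approx cg^2$. A weak defect should then become visible only at a scale exponential in $1/\varepsilon$. An essential singularity was also suggested for TASEP in \cite{CLST}. For TASEP, Basu, Sidoravicius, and Sly \cite{BSS} proved that every slow bond lowers the current, and Sarkar, Sly, and Zhang \cite{SSZ} proved that the effect is smaller than every power of $\varepsilon$. Lattice polymers with a defect line were studied in \cite{AY}. Part (1) gives the order of the exponent from both sides, at positive temperature and in the model for which the prediction was made. We do not determine whether $\varepsilon\log\J_2(-\varepsilon)$ converges.

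We are not aware of an earlier prediction of part (2). It is an effect of the noise: for the deterministic heat equation, a vertex with $A\ge0$ has no bound state for any $n$.

\subsection{Outline and Discussion}
For part (1) we give a meaning to the running coupling $g$ and prove the predicted flow as two inequalities. Switch the defect on for a time $T$ in a stationary system of length $L$, and multiply the mean gain in free energy by $L$. As $L\to\infty$ this defines a number $G(T)$. By stationarity, the first-order terms cancel exactly in $G(2T)-2G(T)$. What remains comes from pairs of routes with nearly equal free energy, and we show that it is quadratic in the coupling. A second functional $\Gamma\le G$ is superadditive. Shearing the noise produces nearly tied routes, which shows that $\Gamma(T)/T$ increases at least quadratically. Both functionals are comparable to the largest gain over all endpoints, and this closes the recursion. A loss of $\log(1/\varepsilon)$ in these estimates would change the exponent, and much of the work goes into avoiding one.

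Section \ref{s:tech} states the two inequalities and deduces part (1). Section \ref{s:key} describes the stationary system on the rare event that the polymer is near the defect. Sections \ref{s:upper} and \ref{s:lower} prove the inequalities. There we compare solutions with stationary ones of nearby slopes, a method familiar from last passage percolation \cite{BBS}. Section \ref{s:star} proves part (2). Its lower bound borrows two ideas from \cite{BSS}: translating the defect at random, and improving one path on many scales at once. Appendix \ref{a:tech} proves four technical lemmas.

\section{Background and Main Technical Result}\label{s:tech}

\subsection{Notation}
Constants $c,C>0$ may change from line to line. They may depend on parameters already fixed, but never on $T$, $L$, or the potential $V$ below. Exponents in expressions such as $K^C$ are absolute. A family of random variables has \emph{bounded moments} if it is bounded in $L^p$ for every $p$. A \emph{cell} of length $r$ is an interval $[jr,(j+1)r]$ with $j\in\mathbb Z$. We write $p_t$ for the heat kernel, and
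\[
\ell:=T^{2/3},\qquad f(x):=(1+|x|)^{1/16},\qquad \|b\|_{r,z}:=\sup_{x,y}\frac{|b(x)-b(y)|}{\sqrt r\,(1+|x-y|/r)^{2/3}f((x-z)/r)} .
\]
If $b$ is a two-sided Brownian motion, $\|b\|_{r,z}$ has bounded moments.

\subsection{The polymer on the line}
Let $Z(s,x;t,y)$ be the fundamental solution of \eqref{e:she} on $\R$, again multiplied by $e^{(t-s)/24}$. We abbreviate $Z/p_{t-s}(y-x)$ to $Z/p$. We use the following facts from \cite{AJRS}.
\begin{itemize}
\item $Z/p$ is positive and continuous up to $s=t$. Its law is invariant under translations, reflections of space and of time, and shears.
\item $Z$ satisfies the Chapman--Kolmogorov equation, is independent over disjoint time intervals, and is totally positive in $(x,y)$.
\item Simultaneously for all endpoints, $Z$ defines a Feller law $\langle\cdot\rangle$ on continuous paths $X$ from $(s,x)$ to $(t,y)$, called the polymer.
\end{itemize}
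For a bounded potential $V'(t,x)$ we put $Z^{V'}:=Z\,\langle\exp\int V'(r,X_r)dr\rangle$, and we call the tilted law the polymer with potential $V'$.

\begin{lemma}\label{l:M}
For $T\ge1$, let $M_T\ge1$ be the smallest number such that
\[
|\log(Z/p)(s,x;t,y)|\le M_T\,T^{1/12}(1+t-s)^{1/4}f\big((|x|+|y|)/\ell\big)\qquad(0\le s<t\le T,\ x,y\in\R).
\]
Then $M_T$ has bounded moments.
\end{lemma}

We write $M(I,z)$ for the same variable on a time interval $I$, with space centered at $z$. Outside Section \ref{s:star} we only need the consequence
\begin{equation}\label{e:Theta}
|\log(Z/p)|\le\Theta\, f\big((|x|+|y|)/\ell\big),
\end{equation}
with $\Theta=2M_TT^{1/3}$.

\begin{lemma}\label{l:tube}
Suppose that \eqref{e:Theta} holds with $\Theta\ge1$ for all pairs of times in $[s,t]$, and that $V'\ge0$ satisfies $Z^{V'}\le e^dZ$ for these times. Let $R\ge1$, $|x|,|y|,a\le R\ell$, $v\le t-s$, and $a^2/v\ge C(d+\Theta f(R))$. Then, except with probability $e^{-ca^2/v}$, the polymer with potential $V'$ stays within $a$ of the segment from $(s,x)$ to $(t,y)$ throughout $[s,s+v]\cup[t-v,t]$. Consequently, deleting $V'$ outside this tube at those times lowers $\log Z^{V'}(s,x;t,y)$ by at most $2e^{-ca^2/v}$.
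\end{lemma}

Brownian motion with any drift is stationary for the KPZ equation, modulo constants. We also need the joint stationary law for two drifts.

\begin{theorem}[Theorems 1.1 and 1.2 of \cite{GRSS}; Theorem 5 of \cite{OY}]\label{t:two}
Let $W_1,W_2$ be independent two-sided Brownian motions with drifts $\lambda_1<\lambda_2$, and set
\[
Q(z):=\log\int_{-\infty}^ze^{(W_2-W_1)(x)-(W_2-W_1)(z)}dx,\qquad h^1:=W_1,\qquad h^2:=W_2+Q .
\]
Modulo constants, $(h^1,h^2)$ is stationary for two KPZ equations with the same noise, and $h^2$ is a Brownian motion with drift $\lambda_2$. The variable $e^{-Q(z)}$ is $\mathrm{Gamma}(\lambda_2-\lambda_1)$ distributed and is independent of the increments of $h^2$ on $(-\infty,z]$.
\end{theorem}

Let $h,\tilde h$ be two solutions at time $0$, started from arbitrary data at time $-\sigma$, and let $x<x'$. Suppose that, for some $a$, the $h$-polymer ending at $x'$ starts in $(-\infty,a]$ and the $\tilde h$-polymer ending at $x$ starts in $[a,\infty)$, each with probability at least $1/2$. Then
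\begin{equation}\label{e:cross}
h(x')-h(x)\le\tilde h(x')-\tilde h(x)+\log4 .
\end{equation}
Indeed, $\rho(y)=Z(-\sigma,y;0,x')/Z(-\sigma,y;0,x)$ is increasing by total positivity, so $e^{h(x')}\le2\rho(a)e^{h(x)}$ and $e^{\tilde h(x')}\ge\frac12\rho(a)e^{\tilde h(x)}$.

\subsection{The kernel at a junction}\label{ss:junction}
Split a function on $S_n$ into its average over the edges and a remainder. The average satisfies a Robin condition and the remainder a Dirichlet condition. The heat kernel for \eqref{e:vertex} is therefore
\begin{equation}\label{e:pA}
p^A_t(x,y)=p^{\mathrm D}_t(x,y)-\frac2n\int_0^\infty e^{-Aw}p_t'(|x|+|y|+w)\,dw ,
\end{equation}
where $p^{\mathrm D}$ is the kernel killed at the vertex. The kernel $\Zs$ is given by the chaos series built from $p^A$. On bounded time intervals $p_t^A(x,y)\le C p_t(|x|-|y|)$, uniformly for $A$ bounded below, so the series converges in every $L^p$. Identities involving $\Zs$, such as Chapman--Kolmogorov, are only needed for almost all endpoints.

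Conditioning on finitely many Gaussian coordinates of the noise turns the series into a Feynman--Kac integral. The paths are Brownian paths on $S_n$, weighted by $e^{-A\times(\text{local time at }0)}$. By martingale convergence, $\Zs$ is nonnegative, is nonincreasing in $A$, and decreases when the set of paths is restricted. The paths avoiding the vertex give a kernel $\ZD\le\Zs$. If the noise of an edge is extended to a line, then $\ZD$ equals $Z$ times the polymer probability of avoiding $0$. This identity holds for cylinder events by Chapman--Kolmogorov and extends by a monotone class argument.

Let $\Phi$ be the same series with the noise doubled. Then $\Zs$ is the image of $\Phi$ under the Ornstein--Uhlenbeck operator with correlation $1/2$. Borell's reverse hypercontractivity \cite{Bor} gives $\|\Zs\|_{-1}\ge\|\Phi\|_{1/2}$, and H\"older's inequality turns this into
\begin{equation}\label{e:neg}
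\E[1/\Zs]\le\E[\Phi^2]/(\E\Zs)^3 .
\end{equation}
Thus $\omega(T)$ is finite. Restrict the Chapman--Kolmogorov integral to a unit interval and apply Jensen's inequality. This shows that averages of $\log\Zs$ over unit intervals are superadditive under concatenation. Hence $\omega$ is superadditive, and changing $U$ costs only two connecting steps. This justifies Definition \ref{d:J}.

The kernel of the finite star dominates the kernel killed at distance $L$. The latter satisfies \eqref{e:neg} and increases to $\Zs$. Corollary \ref{c:finite} therefore follows from Theorem \ref{t:main}, by monotone convergence at fixed $T$ and superadditivity.

\subsection{A weak defect and its running coupling}
Until the end of Section \ref{s:lower}, $V\ge0$ is a bounded function supported in $[-1,1]$ with $\int V=\varepsilon\in(0,1]$. Define $\omega$ and $\J(V)$ as in Definition \ref{d:J}, from $Z^V$ and $U=[1,2]$. Our main technical result is uniform in the shape of $V$.

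\begin{theorem}\label{t:V}
There are $c,C,\varepsilon_0>0$ such that $e^{-C/\varepsilon}\le\J(V)\le e^{-c/\varepsilon}$ whenever $\varepsilon\le\varepsilon_0$.
\end{theorem}

We call $D:=\log(Z^V/Z)\ge0$ the \emph{gain}, and write $D^I$ for the gain when $V$ acts only during the time interval $I$. Set
\[
\D(I):=\sup\{D(s,x;t,y):s<t\text{ in }I,\ x,y\in\R\},\qquad m(T):=\E\,\D([0,T]).
\]
The variable $\D(I)$ is increasing in $I$, subadditive when $I$ is split, and at most $\|V\|_\infty|I|$.

\begin{lemma}\label{l:D}
\begin{enumerate}
\item The supremum defining $\D$ may be restricted to $|x|,|y|\le1$.
\item $\PP(\D([0,T])>2jm(T))\le2^{-j}$ for integers $j\ge1$, and $\PP(\D([0,T])>m(T)/2)\ge p_0$ for an absolute $p_0>0$.
\item $m(1)\le C\varepsilon$.
\item For integers $T\ge1$, $\ \omega(T)\le\J(V)T\le m(T)\le\omega(T)+CT^{1/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply the strong Markov property of the polymer at its first visit to $[-1,1]$. Then do the same with time reversed.

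For (2), stop when $\D([0,t])$ reaches $a$. Subadditivity and independence give $\PP(\D>a+b)\le\PP(\D\ge a)\PP(\D>b)$. So $\PP(\D>ja)\le2^{-j}$ whenever $\PP(\D\ge a)\le1/2$. Take $a=2m(T)$, and use the Paley--Zygmund inequality for the second claim.

For (3), with probability above $1/2$ we have $1/C\le Z/p\le C$ for times in $[0,1]$ and positions in $[-1,1]$. Expanding the exponential and comparing with the Brownian bridge gives $e^D\le1+\sum_{j\ge1}(C\varepsilon)^j/\sqrt{j!}$ there. So $a=C\varepsilon$ is allowed in the preceding paragraph.

In (4), the first inequality is superadditivity, and the second follows from $\omega(kT)\le km(T)+C(kT)^{1/3}$. For the third, let $|x|,|y|\le1$ and $x',y'\in[1,2]$. Replacing $D(s,x;t,y)$ by $D^{[s+1,t-1]}(s,x;t,y)$ costs at most $2\max_{j\le T}\D([j,j+2])$, which has mean $O(\log 2T)$. Expand the remaining partition function in powers of $V$. Every term containing $V$ begins with a factor $Z(s,x;r,z)\le e^{CM_TT^{1/3}}Z(0,x';r,z)$, where $r\ge s+1$ and $|z|\le1$, and ends with a similar factor. Hence $D^{[s+1,t-1]}(s,x;t,y)\le\log Z^V(0,x';T,y')+CM_TT^{1/3}$. Take the supremum and average.
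\end{proof}

We now define the running coupling. Let $h,B$ be two-sided Brownian motions, independent of each other and of the noise, and let $w_L(x):=\exp(-L^{-1/4}(|x|-L)_+)$. On a time interval $[s,t]$, mix the point-to-point polymers with weight $e^{h(x)}Z(s,x;t,y)e^{B(y)}dx\,dy$. Multiply by $w_L(X_r)$ at one time $r\in[s,t]$ and normalize. We denote this \emph{stationary polymer} by $\langle\cdot\rangle_L$. Let $\Lim$ be the limit as $L\to\infty$ along a fixed ultrafilter.

\begin{definition}
For $[s,t]\supset[0,T]$, set
\[
G(T):=\Lim L\,\E\log\big\langle e^{\int_0^TV(X_q)dq}\big\rangle_L,\qquad\Gamma(T):=\Lim L\,\E\big\langle D(0,X_0;T,X_T)\big\rangle_L ,
\]
and $g(T):=G(T)/T$, $\gamma(T):=\Gamma(T)/T$.
\end{definition}

\begin{lemma}\label{l:move}
These limits do not depend on $s$, $t$, or $r$.
\end{lemma}

Jensen's inequality gives $\Gamma\le G$. Applied conditionally on the endpoints, it also gives $\Gamma(S+T)\ge\Gamma(S)+\Gamma(T)$. By convexity, halving $V$ at least halves $G$. In the next two propositions $T$ is a power of $2$, and the constants depend only on $K_0\ge1$.

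\begin{proposition}\label{p:upper}
If $\mu:=\max\{m(T),T^{1/4}\}\le K_0T^{1/3}$, then
\[
g(T)\le C\mu T^{-1/3},\qquad g(2T)\le g(T)+C\mu^2T^{-2/3}.
\]
\end{proposition}

In particular $G$ and $\Gamma$ are finite. Call $T$ \emph{regular} if $T^{1/4}\le m(T)\le K_0T^{1/3}$ and $m(\tau)\le K_0(\tau/T)^{1/4}m(T)$ for all dyadic $\tau\in[1,T]$.

\begin{proposition}\label{p:lower}
We have $\gamma(1)\ge c\varepsilon$. There are $c>0$ and a dyadic integer $k$ such that every regular $T\ge C$ satisfies
\[
\gamma(T)\ge c\,m(T)T^{-1/3},\qquad\gamma(2T)\ge\gamma(T/k)+c\,m(T)^2T^{-2/3}.
\]
\end{proposition}

\subsection{Proof of Theorem \ref{t:main}(1)}

\begin{proof}[Proof of Theorem \ref{t:V}]
Let $(\mathrm P_T)$ be the statement that $m(\tau)\le K_0\tau^{1/3}$ for all dyadic $\tau\in[1,T]$. It implies
\begin{equation}\label{e:H}
m(T)\le C\big(\gamma(T)+T^{-1/12}\big)T^{1/3}.
\end{equation}
To see this, let $\tau\le T$ maximize $m(\tau)\tau^{-1/4}$. Either the maximum is at most $C$, or $\tau$ is large and regular. In the second case $m(T)\le(T/\tau)^{1/4}m(\tau)\le C\gamma(\tau)T^{1/3}$, and $\gamma(\tau)\le\gamma(T)$ by superadditivity.

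\emph{Upper bound.} Take $K_0=2$. Suppose that $(\mathrm P_T)$ holds and that $g(T)+T^{-1/12}$ is below a small constant. Then \eqref{e:H} and $m(2T)\le2m(T)$ give $(\mathrm P_{2T})$, and Proposition \ref{p:upper} gives
\begin{equation}\label{e:flow}
g(2T)\le g(T)+C\big(g(T)+T^{-1/12}\big)^2 .
\end{equation}
Fix a large dyadic $T_0$, and then $\varepsilon_0$ so small that $m(T_0)\le1$ for $\varepsilon\le\varepsilon_0$. Then $(\mathrm P_{T_0})$ holds and $g(T_0)\le\eta:=CT_0^{-1/12}$. Keep the shape of $V$ fixed and put
\[
\varepsilon_j=2^{-j}\varepsilon_0,\qquad T_j=2^{12j}T_0,\qquad\eta_j=2^{-j}\eta\ge T_j^{-1/12}.
\]
We claim that, at strength $\varepsilon_j$, $(\mathrm P_{T_j})$ holds and $g(T_j)\le a_j\eta_j$ with $a_j\le2$. Given this for $j$, twelve steps of \eqref{e:flow} yield $(\mathrm P_{T_{j+1}})$ and $g(T_{j+1})\le a_j\eta_j+C\eta_j^2$. Halving $V$ lowers $m$ and at least halves $g$. So we may take $a_0=1$ and $a_{j+1}=a_j+C\eta_j$, which stays below $2$ if $T_0$ is large.

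From $T_j$ on, each doubling raises $g$ by at most $C\eta_j^2$ as long as $g\le3\eta_j$. Hence $(\mathrm P_T)$ persists for $c/\varepsilon_j$ further doublings. Lemma \ref{l:D}(4) gives $\J(V)\le2T^{-2/3}\le e^{-c/\varepsilon_j}$. Other strengths follow by monotonicity.

\emph{Lower bound.} By Lemma \ref{l:D}(4) there is $K_0$ such that $m(T)>K_0T^{1/3}$ implies $\J(V)\ge T^{-2/3}$. It suffices to show that $(\mathrm P_{T_*})$ forces $T_*\le e^{C/\varepsilon}$.

For $\varepsilon^{-13}\le T\le T_*$ we have $\gamma(T)\ge c\varepsilon$, which is much larger than $T^{-1/12}$. By \eqref{e:H} and Proposition \ref{p:upper}, $m(T)T^{-1/3}$ is then comparable to $\gamma(T)$. Applying \eqref{e:H} at smaller times shows that $T$ is regular, with a larger constant. So
\[
\gamma(2T)\ge\gamma(T/k)+c\gamma(T/k)^2 .
\]
Since $\gamma\le C$ up to time $T_*$, each such step lowers $1/\gamma$ by a constant. As $1/\gamma\le C/\varepsilon$, at most $C/\varepsilon$ consecutive steps are possible.
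\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(1)]
Take $V_j=\varepsilon j\one_{[0,1/j]}$. Then $Z^{V_j}$ is the chaos series built from the heat kernel of $\frac12\partial_x^2+V_j$. On bounded time intervals these heat kernels are at most $Cp$, and they converge to \eqref{e:pA} with $n=2$ and $A=-\varepsilon$. Thus $Z^{V_j}\to\Zs$ in $L^2$. Since $Z^{V_j}\ge Z$, the numbers $\omega(T)$ converge as well. Lemma \ref{l:D}(4) is uniform in $j$, so $\J(V_j)\to\J_2(-\varepsilon)$.

For $A\ge0$ we have $\ZD\le\Zs\le Z$. Then $|\omega(T)|\le CT^{1/3}$, by Lemma \ref{l:M} and Lemma \ref{l:dir} below.
\end{proof}

\section{Two Key Estimates}\label{s:key}

The stationary polymer visits a given window of length $r$ with probability of order $r/L$. The first estimate shows that the local environment still has good tails on this rare event. The second shows that the polymer can be steered within the window at constant cost. Both rest on the following barrier bounds.

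\begin{lemma}\label{l:barrier}
Let $h,B$ be independent two-sided Brownian motions and $H=h+B$. For $L,b,k\ge1$,
\begin{align}
&\PP\big(H\le bf^2\text{ on }[0,L]\big)\le Cb^2L^{-1/2},\label{e:b1}\\
&\PP\big(H\le bf^2\text{ on }[-L,L],\ \|h\|_{1,0}+\|B\|_{1,0}\ge k\big)\le C_p\,b^4k^{-p}L^{-1},\label{e:b2}\\
&\PP\big(H(x)\le2-(1+|x|)^{1/4}\text{ on }[-L,L]\big)\ge cL^{-1}.\label{e:b3}
\end{align}
\end{lemma}

\begin{proof}
Let $\psi$ be convex or concave, with $\psi(0)>0$ and $\int_1^\infty|\psi(x)|x^{-3/2}dx<\infty$. By \cite{Uch}, Brownian motion stays below $\psi$ on $[0,L]$ with probability of order $L^{-1/2}$. This gives \eqref{e:b3}, and it gives \eqref{e:b1} after rescaling $x$ by $b^{8/3}$.

For \eqref{e:b2}, let $j\ge0$ be the first index such that a pair $x,y\in[-2^j,2^j]$ contributes at least $k/3$ to one of the norms. A given $j$ occurs with probability at most $C^{j+1}\exp(-ck^22^{j/8})$. Apply the Markov property at $\pm2^j$, the bound \eqref{e:b1} with $b$ replaced by $2^{j+1}b+|H(\pm2^j)|$, and the Cauchy--Schwarz inequality. If $2^j>L/2$, use $1\le2^{j+1}/L$ in place of \eqref{e:b1}. Then sum over $j$.
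\end{proof}

Place the weight $w_L$ at time $0$. Let $h_\sigma$ be the stationary solution at time $-\sigma$ and $h=h_0$. Let $B$ be the independent Brownian profile obtained by solving backward from the future. The law of $X_0$ is
\[
\pi(dx)\propto e^{H(x)}w_L(x)\,dx,\qquad H=h+B .
\]
For $r=\sigma^{2/3}\ge1$ and $r,|z|\le L/4$, set
\[
\Y_{r,z}:=M([-\sigma,0],z)+\|h_\sigma\|_{r,z}+\|B\|_{r,z}+Y_0,\qquad\mathcal N_K:=\big\{\pi([z-Kr,z+Kr])\ge e^{-K\sqrt r}\big\}.
\]
Here $Y_0\ge0$ is any variable with bounded moments that depends only on the noise in $[-\sigma,0]$ and on independent extra randomness.

\begin{lemma}\label{l:decouple}
Let $K\ge2$ and $k\ge1$.
\begin{enumerate}
\item On $\{\Y_{r,z}\le K\}$, the oscillations of $h$ and $B$ on $[x-r,x+r]$ are at most $K^C\sqrt rf((x-z)/r)^2$. If also $\mathcal N_K$ holds, the same expression bounds $H(x)-H(z)$ from above for $|x-z|\le L/2$.
\item $\PP(\Y_{r,z}\ge k,\ \mathcal N_K)\le C_pK^Ck^{-p}\,r/L$. In particular $\E\,\pi([z,z+r])^{1/2}\le Cr/L$.
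\end{enumerate}
\end{lemma}

\begin{proof}
On $\{\Y_{r,z}\le K\}$, the quantity $e^{h(x)-h_\sigma(x)}$ is the mean of $\exp O\big(K\sqrt rf((x-z)/r)(1+|N|/r)\big)$ over a Gaussian $N$ of variance $\sigma$. Hence
\[
|h(x)-h_\sigma(x)|\le CK^2\sqrt rf((x-z)/r)^2 ,
\]
which gives the oscillation bound. On $\mathcal N_K$ we have $\int_x^{x+r}e^H\le e^{K\sqrt r}\int_{z-Kr}^{z+Kr}e^H$. This gives the barrier for $H$, and the same barrier for $h_\sigma+B$.

For (2), split according to $\Y_{r,z}\in[k',2k')$ with $k'=2^jk$. On that event and $\mathcal N_K$, the process $h_\sigma+B$ obeys the barrier with constant $(K+k')^C$. Either $M+Y_0\ge k'/2$, which is independent of the increments of $h_\sigma$ and $B$, or the two norms sum to at least $k'/2$. By \eqref{e:b1} and \eqref{e:b2} the probability is at most $C_p(K+k')^C(k')^{-p}r/L$. Sum over $j$. The last claim follows from the case $k=1$ by summing over $K$.
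\end{proof}

\begin{lemma}\label{l:force}
Fix $K,\theta>0$. Let $T\ge1$, let $U,U'\subset[-K\ell,K\ell]$ be intervals of length $\theta\ell$, and let $F(x,y)\ge0$ depend on the noise in $[0,T]$. Let $\mathcal M$ be the event that $Z(0,\cdot\,;T,\cdot)$ satisfies \eqref{e:Theta} with $\Theta=KT^{1/3}$. Then, with the weight at time $0$,
\[
\Lim L\,\E\langle F(X_0,X_T)\rangle_L\ge c(K,\theta)\,\ell\ \E\Big[\one_{\mathcal M}\inf_{U\times U'}F\Big].
\]
\end{lemma}

\begin{proof}
Condition on a noise in $\mathcal M$. Rescale space by $\ell$ and the boundary data $h,B$ by $\beta=T^{1/3}$. The endpoints have density proportional to
\[
w_L(\ell x)\exp\Big(\beta\big[h(x)+B(y)-\tfrac12(x-y)^2+O(Kf(|x|+|y|))\big]\Big).
\]
Let $\mathcal A$ be the event that the barrier in \eqref{e:b3} holds for $|x|\le2L/\ell$ and that $\|h\|_{1,0}+\|B\|_{1,0}\le k$. For a large constant $k$, Lemma \ref{l:barrier} gives $\PP(\mathcal A)\ge c\ell/L$.

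On $\mathcal A$ the bracket is at most $C-\frac12|x|^{1/4}-\frac14(x-y)^2$ for $|x|\le2L/\ell$. For large $L$ the weight makes the remaining $x$ negligible. So the total mass is at most $e^{C\beta}$, while the density on $U\times U'$ is at least $e^{-C\beta}$.

Now add to $h$ a smooth bump of height $P$, supported in $U$ and flat on its middle half. Do the same for $B$ and $U'$. The mass of $U\times U'$ becomes at least $ce^{(2P-C)\beta}$, and its complement has mass at most $e^{(P+C)\beta}$. For a large constant $P$, the endpoints thus lie in $U\times U'$ with probability at least $1/2$. The Cameron--Martin density of this shift is bounded below on $\mathcal A$, so the shifted event has probability at least $c\ell/L$.
\end{proof}

\section{Upper Bound on the Flow}\label{s:upper}

This section proves Proposition \ref{p:upper}. In terms of $G$, we must show that $G(T)\le C\mu\ell$ and $G(2T)-2G(T)\le C\mu^2\sqrt\ell$. Since $\mu\ge T^{1/4}$, errors of size $T^{1/6}\ell$ are acceptable in the second bound.

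\subsection{Reduction to pairs of positions}
Let $V$ act during $[-T,0]$. It changes the profile at time $0$ from $h$ to $h+\Delta$, where $0\le\Delta\le d:=\D([-T,0])$. Letting $V$ act during $[0,T]$ changes $B$ to $B+\Delta'$, and $(B,\Delta')$ is an independent copy of $(h,\Delta)$ modulo constants in the profiles. By Lemma \ref{l:move} and Cauchy--Schwarz,
\[
G(T)=\Lim L\,\E\log\pi(e^\Delta),\qquad G(2T)=\Lim L\,\E\log\pi(e^{\Delta+\Delta'})\le\Lim L\,\E\log\pi(e^{2\Delta}).
\]
Let $\tilde\pi\propto e^{2\Delta}\pi$ be the tilted probability measure. Convexity of $\theta\mapsto\log\pi(e^{\theta\Delta})$ gives
\begin{equation}\label{e:conv}
G(T)\le\Lim L\,\E\tilde\pi(\Delta),\qquad G(2T)-2G(T)\le2\Lim L\,\E[\tilde\pi(\Delta)-\pi(\Delta)].
\end{equation}

Put $Y:=M([-T,0],0)+\|h_T\|_{\ell,0}+d/\mu$. This variable is independent of $B$, and it is at most $\Y_{\ell,0}$ with $Y_0=d/\mu$. For fixed $V$ and $T$ the integrands are bounded, so we may discard the event $Y>\sqrt L$.

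Let $W_Y:=[-CY\ell,CY\ell]$ with $C$ large, and take $x\notin W_Y$. By \eqref{e:Theta}, the polymer with potential $V$ ending at $x$ starts within $|x|/2$ of $x$, except with probability $e^{-cx^2/T}$. Lemma \ref{l:tube} then gives
\begin{equation}\label{e:local}
e^{2d}\Delta(x)\le e^{-cx^2/T}.
\end{equation}
Since $\tilde\pi\le e^{2d}\pi$, Lemma \ref{l:decouple}(2) shows that the complement of $W_Y$ contributes at most $C\ell$ to $\Lim L\,\E\tilde\pi(\Delta)$. Also
\[
\tilde\pi(W_Y)\le\sum_{j\ge0}e^{-j}\one\{\pi(W_Y)\ge e^{-2d-j-1}\},\qquad d\le Y\mu\le K_0Y\sqrt\ell .
\]
Applying the same lemma on each event $Y\in[K,2K)$ gives $G(T)\le C\mu\ell$.

For the second bound it remains to estimate $\iint_{x'\in W_Y}(\Delta(x')-\Delta(x))_+\,\pi(dx)\tilde\pi(dx')$. We sort the pairs by their distance. Consider the scales $r=2^{-j}\ell$ with $r\ge\min\{\mu^2,\ell\}$, and let $r_0$ be the smallest. For a cell $U$ of length $r$, define
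\[
\Omega_U:=\sup\{\Delta(x')-\Delta(x):x'\in U,\ |x-x'|\le4r\},\qquad U^{\mathrm{far}}:=\{x:\operatorname{dist}(x,U)\ge r\}.
\]
We make two exceptions: $\Omega_U:=d$ if $r=\ell$, and $U^{\mathrm{far}}:=\R$ if $r=r_0$. The double integral is at most $\sum_r\Sigma_r$, where
\[
\Sigma_r:=\sum_{U\cap W_Y\ne\emptyset}\Omega_U\,\tilde\pi(U)\,\pi(U^{\mathrm{far}}).
\]

\subsection{The cost of a near tie}
Let $K\ge2$, and let $\mathcal B$ be an event determined by the past, on which $d\le K\mu$. We claim that
\begin{equation}\label{e:tie}
\E\big[\one_{\mathcal B}\,\tilde\pi(U)\pi(U^{\mathrm{far}})\big]\le\frac{CK\mu}{\sqrt r}\,\PP\big(\mathcal B,\ \pi(U)\ge e^{-CK\sqrt r}\big)+Ce^{-K\mu}\frac rL .
\end{equation}
Set $t=7K\mu\le CK\sqrt r$. If $\pi(U)$ or $\pi(U^{\mathrm{far}})$ is below $e^{-t}$, the product is at most $e^{2d-t/2}\pi(U)^{1/2}$, which gives the last term. For $r=r_0$ we have $\mu/\sqrt r\ge1/2$, and nothing more is needed.

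Let $r>r_0$. By symmetry it suffices to treat the event that $\pi(U)\ge e^{-t}$ and that the right half $U^+$ of $U^{\mathrm{far}}$ has mass at least $e^{-t}/2$. Write $B=\hat B+N\chi$, where $N$ is the increment of $B$ across the gap between $U$ and $U^+$, and $\chi$ rises linearly from $0$ to $1$ across that gap. Then $N$ is Gaussian with variance $r$ and is independent of $\hat B$ and the past. Condition on these.

The ratio $\pi(U^+)/\pi(U)$ is a constant times $e^N$, so our event confines $N$ to an interval $\mathcal I$ of length $2t+1$. Also $\log\pi(U)$ is $1$-Lipschitz in $N$. So if the event is possible at all, then $\pi(U)\ge e^{-CK\sqrt r}$ whenever $\operatorname{dist}(N,\mathcal I)\le\sqrt r$. Finally,
\[
\PP(N\in\mathcal I)\le C|\mathcal I|\,r^{-1/2}\,\PP(\operatorname{dist}(N,\mathcal I)\le\sqrt r),
\]
as one sees by moving from $\mathcal I$ toward the origin. This proves \eqref{e:tie}.

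\subsection{The gain is usually flat near the polymer}
Let $\rho=r/\ell$ and $k=C_1\rho^{-\delta}$, where $C_1$ is a large constant and $\delta$ a small one. We claim that a cell $U$ at distance $a\le Ck\ell$ from the origin satisfies
\begin{equation}\label{e:flat}
\PP\big(Y<k,\ \Omega_U>4,\ \pi(U)\ge e^{-Ck\sqrt r}\big)\le C_\delta k^C\,\frac rL\Big(\frac r{r+a}\Big)^{3/5}.
\end{equation}
Any exponent above $1/2$ would suffice. If $a\le k^{10}r$, which includes the case $r=\ell$, this is Lemma \ref{l:decouple}(2). So assume $a>k^{10}r$. By reflection we may assume that $\Delta(x')-\Delta(x)>4$ for some $x<x'$ in $[z,z+9r]$, the interval concentric with $U$.

\emph{Comparison with a second slope.} Put $s=a/k^4\le\ell$, $\sigma=s^{3/2}$, and $\lambda=k^2/\sqrt s$. Let $W$ be an independent Brownian motion with drift $\lambda$. Build $h^\lambda$ at time $-\sigma$ from $h_\sigma$ and $W$ as in Theorem \ref{t:two}, and evolve it to time $0$ without potential. Work on $\{\Y_{s,z}\le k\}$, with $Y_0=\|W-\lambda\,\cdot\|_{s,z}$.

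The perturbed profile at time $-\sigma$ differs from $h_\sigma$ by at most $d\le Ck\sqrt s$. As in \eqref{e:local}, deleting $V$ during $[-\sigma,0]$ changes $\Delta$ by at most $1/2$ on $[z,z+9r]$. The resulting polymer ending at $x'$ starts to the left of $z+Cks$ with probability at least $1/2$.

On the other hand, the norm bounds give $|Q(y)|\le Ck\sqrt sf((y-z)/s)^3$. So the starting point $z+vs$ of the $h^\lambda$-polymer ending at $x$ has density proportional to
\[
\exp\Big(\sqrt s\,\big[k^2v-v^2/2+O\big(k(1+|v|)\big)\big]\Big).
\]
It lies to the right of $z+Cks$ with probability at least $1/2$. By \eqref{e:cross}, at time $0$ the increasing function $h^\lambda-h$ must rise by more than $1$ on $[z,z+9r]$.

By stationarity, at time $0$ we have $h^\lambda-h=\log\int_{-\infty}^{\,\cdot}e^{W_0-h}$ up to a constant. Here $W_0$ is a Brownian motion with drift $\lambda$, independent of the increments of $h$ and $B$. Therefore
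\begin{equation}\label{e:record}
\int_{-\infty}^ze^{W_0-h}\le\int_z^{z+9r}e^{W_0-h}.
\end{equation}

\emph{Three ordered Brownian motions.} Assume also that $\Y_{r,z}\le k$ and $\|W_0-\lambda\,\cdot\|_{r,z}\le k$. Normalize $h,B,W_0$ to vanish at $z$. By Lemma \ref{l:decouple}(1) and \eqref{e:record}, the function $k^C\sqrt rf((x-z)/r)^2$ bounds $h+B$ for $|x-z|\le L/2$ and bounds $W_0-h$ for $x\le z$.

Let $\Lambda=\lambda^{-2}=a/k^8\ge r$ and $b=k^C\sqrt r(\Lambda/r)^{1/8}$. On $[z-\Lambda,z]$ the three independent Brownian motions satisfy
\[
W_0-b<h<-B+b .
\]
Without drift this has probability at most $C(b^2/\Lambda)^{3/2}\le k^C(r/\Lambda)^{9/8}$, by the Karlin--McGregor formula \cite{KM}. The Girsanov density of the drift on an interval of length $\lambda^{-2}$ has bounded moments. By \eqref{e:b1}, the barrier to the left of $z-\Lambda$ has conditional probability at most $(k^C+|H(z-\Lambda)|/\sqrt\Lambda)^2\,C\sqrt{\Lambda/L}$. The independent barrier to the right of $z$ has probability at most $k^C\sqrt{r/L}$. H\"older's inequality bounds the total by
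\[
Ck^C(r/\Lambda)^{11/10}\sqrt{\Lambda r}/L\le Ck^C(r/L)(r/a)^{3/5}.
\]

We assumed three bounds by $k$ along the way. By Lemma \ref{l:decouple}(2) and the independence of $W_0$, the probability that one of them fails while $\pi(U)\ge e^{-Ck\sqrt r}$ is at most $C_pk^{C-p}\ell/L$. For $p$ large this is at most $C_\delta\rho\,r/L$. This proves \eqref{e:flat}.

\subsection{Summation}
The last term of \eqref{e:tie} contributes at most $C\ell/L$ in total below, because there are only $O(\log T)$ scales and $\mu\ge T^{1/4}$.

On $\{Y\in[K,2K)\}$ there are $CK/\rho$ cells, and $\Omega_U\le2K\mu$. By \eqref{e:tie} and Lemma \ref{l:decouple}(2) at scale $\ell$, this event contributes at most $C_pK^{C-p}\rho^{-3/2}\mu^2\sqrt\ell/L$ to $\E\Sigma_r$. For $p$ large, the sum over $K=k,2k,4k,\dots$ is at most $C\rho\,\mu^2\sqrt\ell/L$.

On $\{Y<k\}$ we use $\Omega_U\le4+k\mu\one\{\Omega_U>4\}$. The first term contributes at most $Ck^C\ell/L$. By \eqref{e:tie} and \eqref{e:flat}, the second contributes at most
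\[
Ck^C\,\frac{\mu^2}{\sqrt r}\cdot\frac rL\cdot\rho^{-2/5}=Ck^C\rho^{1/10}\,\frac{\mu^2\sqrt\ell}L .
\]
Choose $\delta$ so that $k^C\le C\rho^{-1/20}$. Summing over $r$ and using \eqref{e:conv} proves Proposition \ref{p:upper}.\qed

\section{Lower Bound on the Flow}\label{s:lower}

This section proves Proposition \ref{p:lower}. On $\{M_1\le K\}$ we have $D(0,x;1,y)\ge\langle\int V\rangle\ge c\varepsilon$ for $x,y\in[0,1]$. So $\gamma(1)\ge c\varepsilon$ by Lemma \ref{l:force}. The other two bounds use the fact that the gain takes only a bounded number of essentially different values.

\subsection{Stable cells}
Fix a window $W=[-K\sigma^{2/3},K\sigma^{2/3}]$. Call an interval $U$ \emph{stable} if
\[
\Big|\log\frac{Z(-\sigma,x;0,z)\,Z(-\sigma,x';0,z')}{Z(-\sigma,x;0,z')\,Z(-\sigma,x';0,z)}\Big|\le4\qquad\text{for all }x,x'\in W,\ z,z'\in U .
\]

\begin{lemma}\label{l:stable}
Given $K,\delta>0$, take $\theta$ small enough and then $\sigma$ large enough.
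\begin{enumerate}
\item Any given interval in $W$ of length $\theta\sigma^{2/3}$ is stable with probability at least $1-\delta$.
\item With probability at least $1-\delta$, for all $x,y\in W$, the polymer from $(-\sigma,x)$ to $(\sigma,y)$ gives mass at most $\delta$ at time $0$ to the unstable cells of length $\theta\sigma^{2/3}$ in $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda=K'\sigma^{-1/3}$. Let $h^\pm$ be the stationary pair with drifts $\pm\lambda$, evolved from time $-\sigma$ to time $0$ and represented there as in Theorem \ref{t:two}. Let $B^\pm$ be the independent pair evolved backward from time $\sigma$, and put $H^\pm=h^\pm+B^\pm$.

For $K'$ large, \eqref{e:cross} applies with probability at least $1-\delta/4$ to all $x\in W$ and all increments in $2W$. Up to $\log4$, the increments of $\log Z(-\sigma,x;0,\cdot)$ then lie between those of $h^-$ and $h^+$. The same holds in the future with $B^\pm$. For small $\theta$, with probability at least $1-\delta/4$, each of $W_2,h^\pm,B^\pm$ oscillates by at most $u:=\theta^{2/5}\sigma^{1/3}$ on every interval of length $\theta\sigma^{2/3}$ in $2W$. Work on these events.

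Let $U=[z,z']$. The increment of $h^+-h^-$ over $U$ is at most $\log(1+|U|e^{2u-Q(z)})$, and $U$ is stable if this is at most $1$. So instability forces $Q(z)\le3u$. By the Gamma law this has probability at most $C\lambda(1+u)\le C\theta^{2/5}$, which proves (1).

Suppose also that the cell $U$ has mass at least $e^{-u}$ for some $x,y\in W$. The logarithm of the midpoint density then exceeds its values on $U$ by at most $Cu$ anywhere in $2W$. Hence $H^+-H^+(z)\le Cu$ to the left of $z$, and $H^--H^-(z')\le Cu$ to the right of $z'$, within $2W$. Each of these events has probability at most $C\theta^{2/5}$. By Theorem \ref{t:two}, these two events and $\{Q(z)\le3u\}$ are independent. A union bound over the $C/\theta$ cells gives probability $C\theta^{1/5}$. The other unstable cells have total mass at most $Ce^{-u}/\theta$.
\end{proof}

We use the lemma as follows. Let $I=[t_1,t_2]$, let $\sigma$ be a fixed fraction of $T$, and set
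\[
F(z,z'):=D^I(t_1-\sigma,z;t_2+\sigma,z').
\]
Apply the lemma at time $t_2+\sigma$, and apply its time reversal at time $t_1-\sigma$. Suppose that $\Theta$ and $\D(I)$ are at most $CT^{1/3}$, and choose $W$ large. By Lemma \ref{l:tube}, the polymers we consider stay in $\frac12W$, and those with endpoints in $\frac12W$ stay in $W$, with probability close to $1$. Thus:
\begin{itemize}
\item[(F1)] $F$ varies by at most $C$ on a product of two stable cells in $\frac12W$.
\item[(F2)] Consider a polymer on a time interval containing $[t_1-2\sigma,t_2+2\sigma]$, with endpoints within $C\ell$ of the origin, and with potential $V\one_I$ or none. It passes through such a product with probability at least $0.9$.
\end{itemize}
For (F1), restrict the positions at times $t_1,t_2$ to $W$. By stability, moving $z$ or $z'$ within its cell then multiplies $Z^{V\one_I}$ and $Z$ by the same factor, up to a constant. For (F2), condition on the positions at times $t_1-2\sigma,t_1,t_2,t_2+2\sigma$.

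\subsection{A large gain occurs between fixed intervals}
Let $T$ be large and regular, and write $m=m(T)$. Lemma \ref{l:D}(2) and regularity give, for fixed $k$,
\begin{equation}\label{e:short}
\PP\big(\D(I')>m/10\text{ for some }I'\subset[-T,2T]\text{ with }|I'|\le3T/k\big)\le Cke^{-ck^{1/4}}.
\end{equation}
Choose $K$, then $\sigma=T/k$ with $k$ dyadic, and then $\theta$, so that the following hold together with probability at least $p_0/2$:
\begin{itemize}
\item $M_T\le K$ and $m/2<\D([0,T])\le KT^{1/3}$;
\item the event in \eqref{e:short} fails;
\item (F1) and (F2) hold for all $t_1<t_2$ in $\sigma\mathbb Z\cap[2\sigma,T-2\sigma]$.
\end{itemize}

On this event $D(s,x;t,y)>m/2$ for some $|x|,|y|\le1$. Let $I=[t_1,t_2]$ be the largest interval in $[s+2\sigma,t-2\sigma]$ with endpoints in $\sigma\mathbb Z$. Then $D^I(s,x;t,y)\ge3m/10$. Under the polymer with potential $V\one_I$, the mean of $e^{-F}$ is $e^{-D^I(s,x;t,y)}$. So $F\ge3m/10-2$ with probability above $1/2$. By (F1) and (F2), $F\ge m/4$ on some product of cells.

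There are boundedly many choices of times and cells. Hence there are deterministic times $s_1<s_2$ in $\sigma\mathbb Z\cap[0,T]$ and deterministic cells $U,U'$ such that
\begin{equation}\label{e:seed}
\PP\Big(M_T\le K,\ \inf_{U\times U'}D(s_1,\cdot\,;s_2,\cdot)\ge m/4\Big)\ge p_1 ,
\end{equation}
where $p_1>0$ depends only on $K_0$. Lemma \ref{l:force} gives $\Gamma(T)\ge\Gamma(s_2-s_1)\ge c\ell m$. This is the first bound for regular $T$.

\subsection{Creating a near tie}
We now move the endpoints away from the defect until the gain disappears. On the way, the gain must take values that no single route provides, and there Jensen's inequality is strict.

Let $I=[s_1,s_2]$. Let $x_0,y_0$ be the midpoints of $U,U'$, and let $\delta\ell$ be half the length of these cells, so that $|x_0|,|y_0|\ge\delta\ell$. We choose constants in the order $K,R,\sigma_1/T,\theta_1,\tau/T,\theta_2$, with $\tau\le\sigma_1\le\sigma/8$ dyadic. Below, ``typically'' means outside an event of probability $p_1/10$. Set
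\[
\hat I=[s_1-2\sigma_1-\tau,\ s_2+2\sigma_1+\tau],\qquad x_b=x_0+b\operatorname{sgn}x_0,\qquad y_b=y_0+b\operatorname{sgn}y_0\qquad(0\le b\le R\ell).
\]

Shear the field $Z/p$ in the first slab of $\hat I$ of duration $\tau$, so that it moves by $\beta=x_b-x_0$ at the outer end and does not move at the inner end. Do the same in the last slab, with $y_b-y_0$. Call the resulting kernel $Z_b$. For each $b$ it has the law of $Z$. Across the first slab,
\begin{equation}\label{e:shear}
Z_b(x+\beta,z)=Z(x,z)\exp\big(\beta(z-x)/\tau-\beta^2/2\tau\big),
\end{equation}
and similarly across the last.

After enlarging $K$, typically $M([-T,2T],0)\le K$ and $\D([-T,2T])\le KT^{1/3}$. Compose the two sheared slabs with the middle one and compute the Gaussian integral. This shows that every $Z_b$ satisfies \eqref{e:Theta} with $\Theta=CK^2f(R)^2T^{1/3}$, whatever $\tau$ is.

Let $\phi(b)$ be the gain $D^I$ for $Z_b$, from $x_b$ to $y_b$ across $\hat I$. It has four properties.
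\begin{itemize}
\item[(a)] \emph{Typically $\phi(R\ell)\le m/10+1$.} The segment from $x_{R\ell}$ to $y_{R\ell}$ is within $\sqrt R\,\ell$ of the origin for a time at most $2T/\sqrt R$. For large $R$, Lemma \ref{l:tube} removes the potential at all other times, and \eqref{e:short} applies.
\item[(b)] \emph{On the event in \eqref{e:seed}, $\phi(0)\ge m/4-1$.} For small $\sigma_1$, Lemma \ref{l:tube} shows that the free polymer passes through $U\times U'$ with probability at least $1/2$.
\item[(c)] \emph{$|\phi'(b)|\le C\ell/\tau$, with $C$ independent of $\tau$.} By \eqref{e:shear}, the derivative is $1/\tau$ times a difference of mean displacements across the sheared slabs. These are $O(\ell)$ by \eqref{e:Theta}.
\item[(d)] \emph{Typically, for all $b$, the gain $D^I$ for $Z_b$ from any $x\in x_b+[0,\theta_2\ell]$ to any $y\in y_b+[0,\theta_2\ell]$ is $\phi(b)+O(1)$.} By Lemma \ref{l:stable}(1), the two intervals at $b=0$ are typically stable for the outer slabs. By \eqref{e:shear}, stability is the same for every $b$. Now argue as for (F1).
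\end{itemize}

Apply (F1) and (F2) to $I$ with parameters $\sigma_1,\theta_1$. They involve only the unsheared noise, and typically hold. Let $\mathcal V$ contain one value of $F$ from each product of stable cells. Then $|\mathcal V|\le\nu$ for a constant $\nu$ that does not depend on $\tau$.

Call $b$ \emph{good} if $\operatorname{dist}(\phi(b),\mathcal V)\ge m/(100\nu)$. With probability at least $p_1/2$, all the events above hold. By (a) and (b), the values of $\phi$ at good $b$ then cover a set of measure at least $m/10$. By (c), the good $b$ fill a fraction at least $c(\tau/T)mT^{-1/3}$ of $[0,R\ell]$, with $c$ independent of $\tau$.

For fixed $b$, the probability that $\D$ exceeds $(T/\tau)^{1/2}T^{1/3}$ on a sheared slab of $Z_b$ is at most $C(\tau/T)^2mT^{-1/3}$, by Lemma \ref{l:D}(2). Take $\tau/T$ small and use Fubini's theorem. We obtain a deterministic $b$ and an event $\mathcal E$ with
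\[
\PP(\mathcal E)\ge c\,mT^{-1/3},
\]
on which $b$ is good, this bound on $\D$ holds, and all the typical events hold.

Cut $\hat I$ at the times $s_1-\sigma_1$ and $s_2+\sigma_1$ into $I_1,I_2,I_3$. Let $\Psi$ be the sum of the three point-to-point gains along the path, for $Z_b$ and the full potential $V$. Work on $\mathcal E$, take $x,y$ as in (d), and let $\hat D$ be the full gain from $x$ to $y$. Under the free polymer from $x$ to $y$, the following hold together with probability at least $1/2$.
\begin{itemize}
\item $F$ is within $C$ of $\mathcal V$, by (F1) and (F2).
\item $F\le\phi(b)+C$, by (d) and Markov's inequality for $e^F$.
\item $\Psi\le F+1$. Indeed, outside $I$ the path stays within $\delta\ell/4$ of $x_b$ or $y_b$. Lemma \ref{l:tube} then removes $V$ from the sheared slabs, with $v=\tau$, and afterwards from the rest of $\hat I\setminus I$, with $v\le2\sigma_1$.
\end{itemize}
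Since $b$ is good and $m\ge T^{1/4}$ is large, these imply
\[
\Psi\le\phi(b)-m/(100\nu)+C\le\hat D-cm .
\]
Moreover $\langle(\Psi-\hat D)_+\rangle\le\langle e^{\Psi-\hat D}\rangle=1$. So on $\mathcal E$ the nonnegative function $\hat D-\langle\Psi\rangle$ is at least $cm$ on a product of two fixed intervals of length $\theta_2\ell$. Since $Z_b$ has the law of $Z$, Lemma \ref{l:force} gives
\[
\Gamma(|\hat I|)-\Gamma(|I_1|)-\Gamma(|I_2|)-\Gamma(|I_3|)\ge c\,\ell\cdot m\cdot mT^{-1/3}.
\]
All four lengths are multiples of $\tau$, and $|\hat I|\le2T$. Superadditivity gives $\Gamma(2T)\ge(2T/\tau)\Gamma(\tau)+cm^2T^{1/3}$. This proves Proposition \ref{p:lower}.\qed

\section{Junctions of Three or More Edges}\label{s:star}

We prove Theorem \ref{t:main}(2). By monotonicity we may assume that $A$ is large. Constants may depend on $n$, but not on $A$. We use two lemmas.

\begin{lemma}\label{l:dir}
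Let $K\ge\max\{M_T,C\}$ and $1\le x,y\le K\ell$. If $0\le s<t\le T$ and $t-s\ge T/10$, then $\log\ZD(s,x;t,y)\ge-CK^4T^{1/3}$.
\end{lemma}

\begin{proof}
Let $a_j=8^{-j}K^2\ell$ and $\sigma_j=32^{-j}T/40$, and choose $j_x$ with $a_{j_x+1}<x\le a_{j_x}$. Force the path to lie in $[a_j,2a_j]$ at time $s+\sigma_j$ for $0\le j\le j_x$, and do the same backward from $(t,y)$.

We have $a_j^2/\sigma_j=40K^42^{-j}T^{1/3}$ and $8^j\le K^2\ell$. So this ratio is at least a large constant times $KT^{1/12}(1+\sigma_j)^{1/4}f(2K^2)$. By Lemmas \ref{l:M} and \ref{l:tube}, each step has $\ZD\ge Z/2$ and costs at most $CK^42^{-j}T^{1/3}$. The middle step is like the step $j=0$. Sum over $j$.
\end{proof}

\begin{lemma}\label{l:greedy}
Let $M_{i,z}\ge0$, for $1\le i\le k$ and $z\in\mathbb Z$, have bounded moments and independent rows. For each integer $p\ge1$ there is a variable $\zeta\ge0$ with $\E\zeta\le C_pk$ such that every integer sequence with $z_0=0$ satisfies
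\[
\sum_iM_{i,z_i}^p\le\zeta+C_p\sum_i|z_i-z_{i-1}| .
\]
\end{lemma}

\subsection{The lower bound}
Let $\tau=3\lceil(\log A)^3\rceil$ and $T=2^N\tau$. The integer $N$ is a large constant, fixed at the end. Constants below do not depend on $N$, and $o(1)$ refers to $A\to\infty$. We will find a unit interval with $\omega(T)\ge T^{1/3}$. This gives $\J_n(A)\ge T^{-2/3}$, as required.

\emph{A reference path.} Let $X$ be the polymer on the line over $[0,T]$, with endpoints chosen uniformly in $[0,1]$. Expectations now include $X$. For a dyadic interval $I=[s,t]$ of level $j\in\{0,\dots,N\}$, that is, of length $2^j\tau$, put
\[
\ell_I=|I|^{2/3},\qquad S_I=|X_t-X_s|/\ell_I,\qquad M_I=M\big(I,\ell_I\lfloor X_s/\ell_I\rfloor\big),\qquad Y_I=2+M_I+S_I .
\]
Let $\mathcal T$ be the event that on every such $I$ the path stays within $CM_I(1+S_I)^{1/2}\ell_I$ of its chord. By Lemma \ref{l:tube}, $\PP(\mathcal T)=1-o(1)$. On $\mathcal T$, each half $I'$ of $I$ satisfies
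\begin{equation}\label{e:child}
S_{I'}\le0.9\,S_I+CM_I^2 .
\end{equation}
Write $\operatorname{av}_j$ for the average over level $j$. Lemma \ref{l:greedy} gives
\[
\E[\one_{\mathcal T}\operatorname{av}_jM^p]\le C_p\big(1+\E[\one_{\mathcal T}\operatorname{av}_jS]\big).
\]
Use this with $p=4$, together with \eqref{e:child} and $M^2\le\eta M^4+1/\eta$ for small $\eta$. Then $\E[\one_{\mathcal T}\operatorname{av}_{j-1}S]\le0.95\,\E[\one_{\mathcal T}\operatorname{av}_jS]+C$. Since $S\le1$ at level $N$, these means are bounded. So are the moments of $M$, and then those of $S$, by \eqref{e:child} and Minkowski's inequality. Hence
\begin{equation}\label{e:Y}
\E[\one_{\mathcal T}\operatorname{av}_jY^p]\le C_p\qquad\text{for all }j .
\end{equation}

\emph{A random vertex.} Let $z$ be independent and uniform on $\{2\le|z|\le R\ell\}$, with $R$ a large constant. Regard the two sides of $z$ as edges $1$ and $2$ of the star, and attach the other edges with independent noises. Put
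\[
D_I:=\log(\Zs/Z)(s,X_s;t,X_t),\qquad\Phi:=\max_{\mathcal P}\sum_{I\in\mathcal P}D_I ,
\]
where $\mathcal P$ ranges over the at most $2^{2^N}$ partitions of $[0,T]$ into dyadic intervals. By Chapman--Kolmogorov, $\langle\exp\sum_{\mathcal P}D_I\rangle\le\exp D_{[0,T]}$ for each $\mathcal P$. Jensen's inequality gives $\E\Phi_+\le\E(D_{[0,T]})_++2^{N+1}$. By Lemmas \ref{l:M} and \ref{l:dir}, both $|\log Z|$ and the negative part of $\log\Zs$ across $[0,T]$ have mean $O(T^{1/3})$. Let $\omega_z$ be the function in Definition \ref{d:J} for the interval $[0,1]$ and the vertex at $z$. We have shown that
\begin{equation}\label{e:omega}
\E\,\omega_z(T)\ge\E\Phi_+-CT^{1/3}-2^{N+1}.
\end{equation}

Let $\mathcal C$ be the event that two things hold. First, $|X_t-z|\ge1$ for all $t\in\tau\mathbb Z$. Second, for all integers $s<T$ and all pairs of edges, the average of $\log\Zs(s,\cdot\,;s+1,\cdot)$ over $[1,2]\times[1,2]$ is at least $-4\log A$. By \eqref{e:pA} and \eqref{e:neg}, $\E[1/\Zs]\le CA^3$ on this square. Hence $\PP(\mathcal C)=1-o(1)$. On $\mathcal C$, a change of edge costs at most $4\tau^{1/3}$.

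\emph{Costs.} Work on $\mathcal T\cap\mathcal C$, and let $I$ have level $0$. If $|z-X_s|\ge CY_I^2\ell_I$, then $\ZD\ge Z/2$ by Lemma \ref{l:tube}, so $D_I\ge-1$. Otherwise, go from $X_s$ to distance $[1,2]$ from the vertex, take one unit step to the edge of $X_t$, and go on to $X_t$. By Lemma \ref{l:dir}, this gives $D_I\ge-Y_I^C\tau^{1/3}$. Averaging over $z$ and using \eqref{e:Y}, the total cost of level $0$ has mean at most
\[
2^N+C\,\frac T\tau\cdot\tau^{1/3}\cdot\frac{\tau^{2/3}}\ell=2^N+CT^{1/3}.
\]

\emph{Rewards.} Fix a large constant $K$. If $Y_I\le K$, the path stays within $K'\ell_I$ of $X_s$ during $I$, where $K'=CK^2$. Call $I$ \emph{available} if its level is a multiple of $4$, if $Y_I\le K$, and if $2K'\ell_I\le|z-X_s|\le3K'\ell_I$. The distance from the path to $z$ then stays in $[K'\ell_I,4K'\ell_I]$ during $I$. Since $2^{8/3}>4$, available intervals do not overlap.

On an available $I$, travel to the vertex in the first third, spend the middle third on edge $3$, and return in the last third. By Lemma \ref{l:dir},
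\[
D_I\ge e_I-C(K)|I|^{1/3}.
\]
Here $e_I$ is the average over $[1,2]\times[1,2]$ of $\log\ZD$ on edge $3$ across the middle third. It is independent of the noise on the line, of $X$, and of $z$.

We claim that $\PP(e_I\ge(C(K)+1)|I|^{1/3})\ge c$. Let $\sigma=|I|/3$. In its first and last thirds, connect $[1,2]$ with $U'=[\sigma^{2/3},\sigma^{2/3}+1]$. By Lemma \ref{l:dir}, this costs at most $C\sigma^{1/3}$ with probability at least $1/2$. Cut the remaining time into $k$ slabs of length $\sigma'=\sigma/3k$. On each slab, the average of $\log Z$ over $U'\times U'$ exceeds $2(\sigma')^{1/3}$ with probability at least an absolute $c_0>0$. This follows from the Tracy--Widom limit \cite{ACQ} and the increment bound \eqref{e:inputs}. For large $k$, Lemma \ref{l:tube} gives $\ZD\ge Z/2$ on $U'\times U'$ outside an event of probability $c_0/2$. By independence, $e_I\ge(k^{2/3}3^{-1/3}-C)\sigma^{1/3}$ with probability at least $\frac12(c_0/2)^k$. The claim follows by taking $k$ large.

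By \eqref{e:Y}, for $K$ and then $R$ large, on average half of the intervals of each level have $Y_I\le K$ and $|X_s|\le R\ell/2$. If the level is a multiple of $4$, each of these is available with conditional probability at least $c\ell_I/\ell$. So every such level supplies a mean reward of at least
\[
c\,\frac T{|I|}\cdot\frac{\ell_I}\ell\cdot|I|^{1/3}=cT^{1/3}.
\]
We count a reward of exactly $|I|^{1/3}$ for each success, so restricting to $\mathcal T\cap\mathcal C$ loses only $o(T^{1/3})$. Complete the successful intervals to a partition with intervals of level $0$. This gives $\E\Phi_+\ge(cN-C-o(1))T^{1/3}$. For $N$ large, \eqref{e:omega} provides a $z$ with $\omega_z(T)\ge T^{1/3}$.\qed

\subsection{The upper bound}
View the kernels as operators on $L^2(S_n)$. On $[i,i+1]$ write $\Zs=\ZD+R_i$, with $R_i\ge0$. By \eqref{e:pA}, $\E R_i(x,y)\le CA^{-1}e^{-(|x|+|y|)^2/4}$. Let $r_i$ be the Hilbert--Schmidt norm of $e^{|x|}R_i(x,y)e^{|y|}$. Since $\E R_i^2\le(\E R_i)^{1/2}(\E(\Zs)^3)^{1/2}$, we have $\E r_i^2\le CA^{-1/2}$. So $r_i\le A^{-1/8}e^{\rho_i}$, where $\rho_i\ge0$ and $\E\rho_i\le CA^{-1/8}$.

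For integers $s\le t$, choose $j$ with $2^{j-1}<t-s+1\le2^j$, and an interval $I=[i2^j,(i+2)2^j]$ containing $[s,t+1]$. Let $M_I$ be the maximum of $M(I,0)$ over the edges, each extended to a line. By \eqref{e:Theta}, the operator $e^{-|x|}\ZD(s,x;t,y)e^{-|y|}$ has norm at most
\[
A^{1/16}(t-s+1)^{-2}e^{\zeta_I},\qquad\zeta_I:=\big(CM_I^2|I|^{1/3}-\tfrac1{16}\log A\big)_+ .
\]
For $s=t$ we read $\ZD$ as the identity.

Expand $\Zs(0,\cdot\,;T,\cdot)$ according to the set of steps at which $R_i$ is used. In any one term, each interval $I$ occurs at most four times. Summing over the gaps between these steps gives
\[
\iint_{U\times U}\Zs\le CA^{1/8}\exp\Big(\sum_{i<T}\rho_i+4\sum_I\zeta_I\Big)\sum_{q\ge1}\big(2A^{-1/16}\big)^q ,
\]
where $I$ ranges over the intervals that can occur. The last series converges for large $A$. By Lemma \ref{l:M}, $\E\zeta_I\le C\min\{|I|^{1/3},|I|^{4/3}(\log A)^{-3}\}$. Jensen's inequality now yields
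\[
\J_n(A)\le CA^{-1/8}+C\sum_{j\ge0}\min\big\{2^{-2j/3},\,2^{j/3}(\log A)^{-3}\big\}\le C(\log A)^{-2}.
\]
This completes the proof of Theorem \ref{t:main}.\qed

\appendix
\section{Technical Lemmas}\label{a:tech}

\begin{proof}[Proof of Lemma \ref{l:M}]
Write $F=\log(Z/p)$. For $\sigma\ge1$, $r\le\sigma^{2/3}$, and $1\le u<\sigma/2$, the tail bounds in \cite{CG1,CG2} and \cite[Theorems 1.3 and 1.5]{CGH} give
\begin{equation}\label{e:inputs}
\begin{gathered}
\|F(0,0;\sigma,0)\|_p\le C_p\sigma^{1/3},\qquad\|F(0,0;\sigma,r)-F(0,0;\sigma,0)\|_p\le C_p\sqrt r,\\
\|F(0,0;\sigma+u,0)-F(0,0;\sigma,0)\|_p\le C_pu^{1/3}.
\end{gathered}
\end{equation}
By shear and time reversal, the same bounds hold in every direction and at both endpoints.

First take integer times, with $t-s$ of dyadic order $\sigma$. Consider a sheared box whose time sides are $\sigma$ and whose space sides are $\sigma^{2/3}$. Kolmogorov's chaining argument shows that the supremum of $|F|$ over it has $L^p$ norm at most $C_p\sigma^{1/3}$. The region $|x|+|y|\le R\ell$ is covered by $C(RT/\sigma)^C$ such boxes. So $|F|$ exceeds $KT^{1/12}\sigma^{1/4}R^{1/16}$ somewhere in it with probability at most
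\[
C_p(RT/\sigma)^C\big(K(T/\sigma)^{1/12}R^{1/16}\big)^{-p}.
\]
For large $p$, the sum over dyadic $R$ and $\sigma$ is at most $C_pK^{-p}$.

For $t-s\le2$ we use the growth estimates in \cite[Section 3]{AJRS}. They show that the supremum of $e^{|F|}$ over $0\le s<t\le3$ and $|x|,|y|\le R$ has mean at most $CR^C$. A union bound gives the claim for such $s,t$. Let $M'$ be a constant that works in both cases.

For general $s,t$, apply Chapman--Kolmogorov at $\lceil s\rceil$ and $\lfloor t\rfloor$. The bridge positions at these times have variance at most $1$, so the Gaussian integral gives $M_T\le C(M')^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:tube}]
Let $\Xi$ be the deviation of the path from the segment. The joint density of its values $\Xi_1,\Xi_2$ at two times is at most that of the Brownian bridge, multiplied by
\[
\exp\big(3d+C\Theta f(R)(1+|\Xi_1|/a+|\Xi_2|/a)\big).
\]
For times in $[s,s+v]$, this factor has $L^2$ norm at most $e^{3d+C\Theta f(R)}$ under the bridge. If $|\Xi|$ exceeds $a$ on $[s,s+v]$, then some dyadic subinterval of generation $i$ carries an increment larger than $ca2^{-i/4}$. By Cauchy--Schwarz, the probability is at most
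\[
e^{3d+C\Theta f(R)}\sum_{i\ge0}2^ie^{-c2^{i/2}a^2/v}\le\tfrac12e^{-ca^2/v}.
\]
The other end is symmetric. For the last assertion, note that paths inside the tube do not feel the deleted potential.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:move}]
Enlarging $[s,t]$ changes nothing, because Brownian motion is stationary in both directions of time. Now fix $[s,t]$ and two times $r,r'$.

With probability $1-o(1/L)$, the variables $M([s,t],0)$, $\|h\|_{1,0}$, and $\|B\|_{1,0}$ are at most $L^{1/100}$. On this event, for either position of the weight, $|X_s|\le3L$ except with polymer probability $o(L^{-2})$. Given such an $X_s$, the later displacements at the times $r,r',t$ have a Gaussian density up to a factor $\exp O\big(L^{1/10}(1+|\text{displacements}|)\big)$. So $|X_r-X_{r'}|\le L^{1/5}$, except with polymer probability $o(L^{-2})$. In that case $w_L(X_r)/w_L(X_{r'})=1+o(1)$.

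Hence moving the weight changes the polymer mean of a bounded nonnegative functional by a factor $1+o(1)$ and an additive term $o(L^{-2})$. Apply this to $D(0,X_0;T,X_T)$ and to $e^{\int V}-1$. For the latter, use $\log(1+\kappa y)\le\kappa\log(1+y)$ for $\kappa\ge1$ and $y\ge0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:greedy}]
Let $\Lambda=\sum_i|z_i-z_{i-1}|$, so that $|z_i|\le\Lambda$. The entries above $k^{1/(p+1)}$ contribute at most
\[
\Lambda+\sum_{i,z}\big(M_{i,z}^p\one\{M_{i,z}>k^{1/(p+1)}\}-|z|/k\big)_+ ,
\]
and the sum has bounded mean.

For $j\ge0$ with $s=2^{j(p+1)}\le k$, let $N_j$ count the rows with $M_{i,z_i}>2^j$. Split the rows into $\lceil k/s\rceil$ consecutive groups of size at most $s$. For each group $g$, record two integers: the final position divided by $s$ and rounded down, and $a_g=1+\lceil(\text{distance travelled in }g)/s\rceil$. Given $a_g$ and the earlier records, the position has at most $Ca_g$ possible values.

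Given the whole record, each row of $g$ is confined to $Ca_gs$ sites. Each site exceeds $2^j$ with probability at most $Cs^{-2}$. Let $\bar N\ge N_j$ count the rows in which some allowed site does so. By independence of the rows, $\E e^{\bar N}\le e^{C\sum a_g}$. For $C'$ large, the sum of $\E e^{\bar N-C'\sum a_g}$ over all records is therefore at most $1$.

It follows that $N_j\le\zeta_j+C(k+\Lambda)/s$ for all sequences, with $\zeta_j\ge0$ and $\E\zeta_j\le1$. Multiply by $2^{(j+1)p}$ and sum over $j$.
\end{proof}

\end{document}
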